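# The integral cohomology and instanton Floer rings of the moduli space of rank two bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N_g$ be the moduli space of stable rank two bundles with fixed odd determinant on a curve $\Sigma$ of genus $g$. We give presentations over $\mathbb Z$, in every genus, of the cohomology ring of $N_g$, of its quantum cohomology ring, and of the instanton Floer ring of $\Sigma\times S^1$. All three are specializations of one ring built from the formal group of the Seiberg–Witten elliptic curve. We deduce Mumford's conjecture over $\mathbb Z$, Scaduto's conjectured nilpotency relations, and the Scaduto–Stoffregen conjecture on the framed moduli space. We also show that the Kronheimer–Mrowka coefficients of a simply connected four-manifold of simple type lie in $\mathbb Z[\frac12]$.

## 1. Introduction

### Previous results

In characteristic zero these rings are known. Kirwan [Ki] proved Mumford's conjecture on the relations in $H^*(N_g;\mathbb Q)$, and recursive presentations were found in [Ba, KN, ST, Za]. Muñoz computed the Floer ring [Mu1] and the quantum ring [Mu2].

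Much less was known integrally.

* Atiyah and Bott [AB] showed that $H^*(N_g;\mathbb Z)$ is torsion-free and gave generators.
* Scaduto and Stoffregen [SS1] found a generating function for the pairings of these generators. They computed the nilpotency degree of the degree two class mod 2, and tabulated the mod 2 pairings for $g\le8$. They asked for presentations in all genera. Their motivation was to find the analogue of Muñoz's theorem in characteristic two.
* In [SS2] they conjectured the mod 2 Betti numbers of the framed moduli space, and checked the conjecture for $g\le6$.
* Let $\mathbb V_g$ be the $\mathbb Z/4$-graded integral instanton Floer ring of $\Sigma\times S^1$, for the bundle of odd degree on $\Sigma$. Scaduto [Sc] showed that $\mathbb V_g$ is torsion-free. He predicted the relations $\alpha^g\equiv0\pmod 2$ and $\beta^{\lceil g/2\rceil}\equiv0\pmod4$, and verified them by computer in a quotient of $\mathbb V_g$ for $g\le128$.

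To my knowledge, no presentation over $\mathbb Z$ or $\mathbb F_2$ of any of the three rings was known for general $g$.

### The presentation

Let $\alpha,\beta,\psi_i,\psi_i'=\psi_{i+g}$ $(1\le i\le g)$ be Newstead's generators, of degrees $2,4,3,3$. We call the index $i$ a *handle*. Put
$$a=\tfrac14(\alpha^2-\beta),\qquad \theta_i=\psi_i\psi_i',\qquad \theta=\sum_i\theta_i,\qquad \theta^{[l]}=\theta^l/l!,\qquad\theta_I=\prod_{i\in I}\theta_i .$$
The usual class $\gamma$ is $-2\theta$. Let $\Lambda_g$ be the exterior algebra over $\mathbb Z$ on the $\psi_i,\psi_i'$, with monomial basis $\{\psi_L\}$. Set
$$S_g=\mathbb Z[q,\alpha,a]\otimes\Lambda_g,\qquad \deg q=4 .$$

Let $s=1/t$ have degree 2, and put $z=s-\alpha/2$. Consider the Seiberg–Witten curve
$$Y+q^2/Y=P,\qquad P=s^2-\alpha s+a=z^2-\beta/4 .$$
We expand on the branch $Y=s^2+\cdots$ and put $y=Y-q^2/Y=\sqrt{P^2-4q^2}$. Both $Y$ and $y$ lie in $s^2(1+tS_g[[t]])$. Define
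$$U=\int_\infty^s\Big(\frac{\alpha}{2y}+\frac{\theta P}{y^3}\Big)ds,\qquad W=Y^{1/2}e^U,\qquad G=Y^{-1/2}e^{U}=t\,\mathcal G(t),\qquad \mathcal G=\sum_{k\ge0}e_kt^k .$$
Then $e_k\in S_g\otimes\mathbb Q$ has degree $2k$. For example,
$$e_0=1,\quad e_1=0,\quad e_2=-\frac a2,\quad e_3=-\frac{\alpha a+\theta}3,\quad e_4=\frac{3a^2-2\alpha^2a-4\alpha\theta+4q^2}{8}.$$
Let $\hat A_g\subset S_g\otimes\mathbb Q$ be the $S_g$-algebra generated by the $e_k$.

With $\mathsf x=Y$ and $\mathsf y=-sY$, the curve becomes
$$\mathsf y^2+\alpha\mathsf x\mathsf y=\mathsf x^3-a\mathsf x^2+q^2\mathsf x,$$
and $t=-\mathsf x/\mathsf y$ is its standard formal parameter. Let $F(t_1,t_2)\in\mathbb Z[q,\alpha,a][[t_1,t_2]]$ be its formal group law [Si, IV.1]. The logarithm $\ell$ of $F$ satisfies $\ell'=1/(t^2y)$. Write $\chi(t)=1/Y$, and put
$$c(t)=\frac{s(s-\alpha)}y-\frac{\theta sP}{y^3}-1,\qquad C(t_1,t_2)=\frac{F}{\chi(F)}\cdot\frac{\chi(t_1)-\chi(t_2)}{t_1-t_2}\cdot\exp\!\big(\theta\,\ell'(F)\,\partial_aF\big).$$

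Finally, let $n_i=2s-\alpha+\theta_i/y$. Call $f=f_1\cdots f_g$ *admissible* if each $f_i\in\{y,\ n_i,\ \psi_i,\ \psi_i'\}$. Write $\bar f$ for the result of replacing $y$ by $-y$. Our relations are:

* **(R1)** $t\,\mathcal G'(t)=c(t)\,\mathcal G(t)$.
* **(R2)** $\mathcal G(t_1)\mathcal G(t_2)=C(t_1,t_2)\,\mathcal G(F(t_1,t_2))$.
* **(R3)** For each admissible $f$, the Laurent series $M_f=(fW-q\bar fW^{-1})/y$ is a polynomial in $s$.

Let $\mathbb L_g$ be the quotient of $\hat A_g$ by (R3), that is, by the coefficients of the positive powers of $t$ in the $M_f$.

**Theorem A.** *Relations (R1)–(R3) have coefficients in $S_g$, and they present $\mathbb L_g$ as an $S_g$-algebra on generators $e_1,e_2,\dots$. The ring $\mathbb L_g$ is free over $\mathbb Z[q]$, and*
$$\mathbb L_g/(q)\cong H^*(N_g;\mathbb Z),\qquad \mathbb L_g/(q-1)\cong\mathbb V_g,\qquad \mathbb L_g/(q-(-1)^g)\cong QH^*(N_g;\mathbb Z).$$
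*These isomorphisms match $\alpha,\beta,\psi_i,\psi_i'$ with the generators used by Newstead and Muñoz.*

At $q=0$, the relations (R3) are Mumford's relations, by [Za, (29)]. Thus they are complete over $\mathbb Z$. Reducing mod 2 gives $\mathbb V_g\otimes\mathbb F_2\cong QH^*(N_g;\mathbb F_2)$, as expected in [SS1], together with a presentation. The classical mod 2 ring has a particularly short description.

**Theorem B.** *The ring $H^*(N_g;\mathbb F_2)$ is generated over $\mathbb F_2[\alpha]\otimes\Lambda_g$ by classes $E_j$ of degree $4j$. Put $E(\tau)=1+\sum_{j\ge1}E_j\tau^j$. A complete set of relations is*
$$E(\tau_1)E(\tau_2)=E(\tau_1+\tau_2+\alpha^2\tau_1\tau_2)\prod_{i=1}^g(1+\alpha\theta_i\tau_1\tau_2),\tag{1}$$
$$[\tau^r]\ E(\tau)\prod_{i\in K}\phi_i\prod_{i\in I}(\alpha+\theta_i\tau)=0\qquad(r+|I|+|K|\ge g).\tag{2}$$
*Here $I$ and $K$ are disjoint sets of handles, $\phi_i\in\{\psi_i,\psi_i'\}$, and $[\tau^r]$ extracts a coefficient.*

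**Theorem C.**

1. *In $\mathbb V_g$, both $\alpha^g$ and $\beta^{\lceil g/2\rceil}$ are divisible by 4. The exponents are sharp: $\alpha^{g-1}$ and $\beta^{\lceil g/2\rceil-1}$ are nonzero modulo $(2,\psi_i,\psi_i')$.*
2. *The framed moduli space $N_g^\#=\{\prod[A_i,B_i]=-1\}\subset SU(2)^{2g}$ has mod 2 Poincaré polynomial*
$$(1+T^2)\big(b_g(T)+T^{6g-5}b_g(T^{-1})\big),\qquad b_g(T)=\sum_{j+k<g}\binom{2g}kT^{3k+4j}.$$
*The conjecture of [SS2] holds.*
3. *Let $X$ be a closed, simply connected four-manifold of Kronheimer–Mrowka simple type, with $b^+\ge3$ odd. Write its Donaldson series as $e^{Q/2}\sum_Ka_Ke^K$. Then every $a_K$ lies in $\mathbb Z[\frac12]$.*

Part 1 removes the hypothesis $g\le128$ from the genus bounds of [Sc]. In part 3 the $a_K$ are rational by [KM1]. The stronger statement is predicted by Witten's conjecture, but our proof does not use monopoles.

**Method.** The classical integral generators are Chern classes of high degree, and bubbling obstructs their direct use in Floer theory. We instead prove that Muñoz's rational rings have at most one integral form compatible with change of genus (§6). The obstruction to the integrality of $\mathcal G$ is an additive power series on a formal group, and (R3) forces it to vanish.

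## 2. Quoted results

Sections 3–6 are algebraic. They use Poincaré duality and the following two facts, and §5.4 also uses [SS2]. The Floer-theoretic inputs are stated in §7.

**Fact 1** ([AB]; [Za, (29)]; see [SS1, §§2, 4]). The ring $H^*(N_g;\mathbb Z)$ is torsion-free, with Poincaré polynomial
$$\frac{(1+T^3)^{2g}-T^{2g}(1+T)^{2g}}{(1-T^2)(1-T^4)}.$$
It is generated by $\alpha,a,\psi_i,\psi_i'$ and the Chern classes $\delta_k$ of the direct image of the normalized universal bundle. These satisfy
$$\sum_k\delta_k(s-\alpha)^{2g-1-k}=P^{g-1/2}\exp\int_\infty^s\Big(\frac\alpha{2P}+\frac\theta{P^2}\Big)ds=P^g\,G|_{q=0}.$$
This is Zagier's formula with his variable $x=-1/(2z)$.

Define $\zeta_0=1$ and
$$\zeta_{k+1}=\alpha\zeta_k+k^2\big(\beta+(-1)^k8q\big)\zeta_{k-1}-4k(k-1)\theta\,\zeta_{k-2}.$$
Let $V_g$ be the quotient of $S_g\otimes\mathbb Q$ by all $\omega\zeta_r$, where $\omega\in\Lambda_g\otimes\mathbb Q$ is primitive of exterior degree $k\le g$ and $r\ge g-k$.

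**Fact 2** ([KN, Mu1, Mu2]). The specializations of $V_g$ at $q=0$, $1$, $(-1)^g$ are respectively $H^*(N_g;\mathbb Q)$, $\mathbb V_g\otimes\mathbb Q$ and $QH^*(N_g;\mathbb Q)$. They have the same dimension. In the quantum ring, when $g\le2$, the generator $\beta$ is the classical class plus a constant.

In particular, the graded module $V_g$ is free over $\mathbb Q[q]$.

## 3. The ring $\hat A_g$

Let $A_g\subset\mathbb Q[\alpha,a]\otimes\Lambda_g$ be the image of $\hat A_g$ under $q\mapsto0$. In this section we allow $g=0$.

**Lemma 3.1.** *The series $c$ and $C$ have coefficients in $S_g$, and (R1) and (R2) hold in $\hat A_g$.*

*Proof.* The integrality of $c$ is clear. Relation (R1) follows from $\partial_sY/Y=2z/y$.

Write $Y^{-1/2}=t\eta(t)$, so that $\eta^2=\chi/t^2$ is a unit of $S_g[[t]]$. Since $ds/y=-d\ell$ and $\partial_a(1/y)=-P/y^3$,
$$\mathcal G=\eta\,\exp\big(-\tfrac\alpha2\ell+\theta\,\partial_a\ell\big).$$

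The chord $\mathsf y=\lambda\mathsf x+\nu$ through the points with parameters $t_1,t_2$ has $\nu^{-1}=t_1t_2\Delta$, where $\Delta=(\chi(t_1)-\chi(t_2))/(t_1-t_2)$. The $\mathsf x$-coordinates of its three intersections with the cubic have product $\nu^2$. Hence $\chi(t_1)\chi(t_2)\chi(F)=\nu^{-2}$. Taking square roots and comparing leading terms gives
$$\eta(t_1)\eta(t_2)\eta(F)\,F=\Delta .$$
So $F$ divides $\Delta$ over $\mathbb Q$. Since $(F,t_2)$ is an integral system of formal coordinates, $F$ divides $\Delta$ over $\mathbb Z$. Therefore $\eta(t_1)\eta(t_2)/\eta(F)=F\Delta/\chi(F)$ is integral. So is $C$, because $e^{\theta x}=\prod_i(1+\theta_ix)$.

Relation (R2) now follows from $\ell(t_1)+\ell(t_2)=\ell(F)$ and its derivative with respect to $a$. ∎

Put $\Pi(t)=1-\alpha t+at^2$. At $q=0$ we have $\ell'=1/\Pi$, and
$$F=\frac{t_1+t_2-\alpha t_1t_2}{1-at_1t_2},\qquad C=\frac1{1-at_1t_2}\exp\frac{\theta\,t_1t_2(t_1+t_2-\alpha t_1t_2)}{\Pi(t_1)\Pi(t_2)}.\tag{3}$$

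**Proposition 3.2.**

1. *As an $S_g$-module, $\hat A_g$ is presented by the generators $e_k$ $(k\ge0)$ and the relations (R1). As an algebra, it is presented by (R1) and (R2).*
2. *$\hat A_g/q\hat A_g=A_g$.*
3. *There are homogeneous $\mathbb Z[\alpha,a]$-combinations $\epsilon_\nu$ of the $e_k$, independent of $g$, such that the $\epsilon_\nu\psi_L$ form a $\mathbb Z$-basis of $A_g$.*

*Proof.* By (R2), the $e_k$ span $\hat A_g$ over $S_g$. Write $c=\sum_{j\ge2}c_jt^j$, and consider the map of free $S_g$-modules
$$\Phi:\ r_k\longmapsto ke_k-\sum_jc_je_{k-j}\qquad(k\ge1).$$
Rationally its cokernel is $S_g\otimes\mathbb Q$. For the first assertion it therefore suffices to show that the cokernel is torsion-free. This holds if $\Phi$ is injective mod every prime $p$.

Filter by powers of the ideal $(q,\psi_i,\psi_i')$. This reduces us to the case where these variables are zero, and we may then pass to the field $\Bbbk=\mathbb F_p(\alpha,a)$. The transpose of $\Phi$ is the operator $\partial_t-c/t$ on $\Bbbk[[t]]$, where now $c=-at^2/\Pi$.

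By Jacobson's formula, the $p$-th power of this operator is multiplication by $-(c/t)^p-\partial_t^{p-1}(c/t)$. The constant term of that series is $c_p=-a\alpha^{p-2}+O(a^2)\neq0$. So the transpose is bijective, and $\Phi$ is injective mod $p$.

The algebra presented by (R1) and (R2) is a quotient of $\operatorname{coker}\Phi$ and maps onto $\hat A_g$. This proves part 1.

The same argument presents $A_g$ as a module. This gives part 2, and also $A_g/(\psi_i,\psi_i')=A_0$. Choose the $\epsilon_\nu$ to be a basis of $A_0$. The $\epsilon_\nu\psi_L$ then span $A_g$, and counting ranks shows that they form a basis. ∎

## 4. The deformed Mumford relations

**Proposition 4.1.** *The relations (R3) hold in $V_g$.*

*Proof.* **A generating function.** This step deforms a computation in [Za]. At $\theta=0$ it is the classical generating function for the Stieltjes–Carlitz polynomials.

Let $Z_0$ and $Z_1$ be the even and odd parts of $\sum_k\zeta_kx^k/k!$, and put $w_\pm=\sqrt{1-(\beta\mp8q)x^2}$. The recursion for the $\zeta_k$ says
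$$w_+(w_+Z_0)'=(\alpha-4\theta x^2)Z_1,\qquad w_-(w_-Z_1)'=(\alpha-4\theta x^2)Z_0 .$$
Hence $w_+Z_0=\cosh U_0$ and $w_-Z_1=\sinh U_0$, where $U_0=\int_0^x(\alpha-4\theta x^2)\,dx/(w_+w_-)$.

Substitute $x=-1/(2z)$. Then $zw_\pm=\sqrt{P\pm2q}=Y^{1/2}\pm qY^{-1/2}$. Using $y\,\partial_sy=2zP$, we find
$$U_0=\int_\infty^z\Big(\frac\alpha{2y}-\frac\theta{2z^2y}\Big)dz=U+\frac{\theta}{2zy}.\tag{4}$$

**A module closed under differentiation.** Define $M_f$ by the formula in (R3) for all $f\in V_g[s,y^{\pm1}]/(y^2-P^2+4q^2)$. Let $\mathcal N$ be the set of $f$ for which both $M_f$ and $M_{yf}$ are polynomials in $s$. It is a $V_g[s,y]$-module.

Put $\nabla f=y\,\partial_sf+(s+\theta P/y^2)f$. Since $\partial_sW/W=s/y+\theta P/y^3$, we have $M_{\nabla f}=\partial_sM_{yf}$. Also $y\nabla f=\nabla(yf)-2zPf$. Hence $\nabla\mathcal N\subset\mathcal N$.

**Induction.** Let $\omega$ be a product of factors $\psi_i$, $\psi_i'$ or $\theta_i-\theta_j$, with no handle used twice. Let $I$ be the set of unused handles. Then $\omega$ is primitive of exterior degree $g-|I|$, and $\omega\theta=\omega\sum_{i\in I}\theta_i$. For $J\subset I$ put
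$$f_J=\omega\,y^{|J|}\prod_{i\in I\setminus J}n_i .$$
Every admissible $f$ has this form. We show that $f_J\in\mathcal N$ by induction on $|J|$, for all $\omega$ at once.

Since $n_i=2z\,e^{\theta_i/(2zy)}$, equation (4) gives $f_\emptyset e^{U}=\omega(2z)^{|I|}e^{U_0}$ and $\bar f_\emptyset e^{-U}=\omega(2z)^{|I|}e^{-U_0}$. Therefore
$$M_{f_\emptyset}=\frac{\omega(2z)^{|I|}}z(Z_0+Z_1),\qquad M_{yf_\emptyset}=\frac{\omega(2z)^{|I|}}z\big((P+2q)Z_0+(P-2q)Z_1\big).$$
Both are polynomials, because $\omega\zeta_r=0$ for $r\ge|I|$.

For the inductive step, note that the operator $y\partial_s+\theta_iP/y^2$ sends $n_i$ to $2y$ and $y$ to $Pn_i$. Thus
$$\nabla f_J=sf_J+2\sum_{i\in I\setminus J}f_{J\cup i}+P\sum_{i\in J}f_{J\setminus i},$$
and so $\sum_{i\in I\setminus J}f_{J\cup i}\in\mathcal N$. Moreover $yn_j-yn_i=\theta_j-\theta_i$. Hence $f_{J\cup i}-f_{J\cup j}\in\mathcal N$, by the inductive hypothesis for $\omega(\theta_j-\theta_i)$. Since we are working over $\mathbb Q$, each $f_{J\cup i}$ lies in $\mathcal N$. ∎

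**Lemma 4.2.** *$\alpha^g\in4\mathbb L_g$.*

*Proof.* Take $f=\prod_in_i=\sum_l\theta^{[l]}(2s-\alpha)^{g-l}y^{-l}$. Modulo 4, each $(2s-\alpha)^{g-l}$ has degree at most one in $s$. Also $1/y=O(t^2)$, $W/y=t+O(t^3)$ and $W^{-1}/y=O(t^3)$. So the coefficient of $t$ in $M_f$ is congruent to $(-\alpha)^g$ modulo $4\hat A_g$. ∎

A congruence of this kind was anticipated in [Sc, Conjecture 6.4].

## 5. The classical ring

By Fact 1, the map $A_g\to H^*(N_g;\mathbb Q)$ has image $H^*(N_g;\mathbb Z)$. Its kernel $K_g$ has Poincaré series
$$\frac{T^{2g}(1+T)^{2g}}{(1-T^2)(1-T^4)}.\tag{5}$$
Throughout this section $q=0$, so $y=Y=P$ and $M_f=fG$.

### 5.1. Mumford's conjecture over the integers

**Theorem 5.1.** *The elements $r_{j,k,f}=[t]\,\big(P^j(2z)^kfG\big)$, for $j,k\ge0$ and $f$ admissible, form a $\mathbb Z$-basis of $K_g$. Hence $\mathbb L_g/(q)=H^*(N_g;\mathbb Z)$.*

*Proof.* These elements are $\mathbb Z[\alpha,a]$-combinations of the relations (R3), so they lie in $K_g$ by Proposition 4.1. Their degrees $4j+2k+\deg f$ have generating series (5). It therefore suffices to prove that they are linearly independent in $A_g/p$ for every prime $p$.

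We follow Kirwan's strategy of restricting to Harder–Narasimhan strata, in an algebraic form. For $m\ge0$, define a homomorphism $\varphi_m$ that fixes $\Lambda_g$ and sends
$$\alpha\mapsto(2m+1)h+4\theta/h^2,\qquad\beta\mapsto h^2 .$$
Then $P\mapsto uv$, where $u=s-mh-2\theta/h^2$ and $v=u-h$. Partial fractions in $\partial_s\log G$ give
$$\varphi_m(G)=\frac{v^m}{u^{m+1}}\prod_i\Big(1-\frac{\theta_i(u+v)}{h^2uv}\Big).$$
In particular, $\varphi_m(A_g)\subset\mathbb Z[h^{\pm1}]\otimes\Lambda_g$.

Multiplying the $i$-th factor of this product by the images of $y,n_i,\psi_i,\psi_i'$ gives, respectively,
$$uv-\theta_i(u+v)/h^2,\qquad u+v-4\theta_i/h^2,\qquad\psi_i,\qquad\psi_i' .$$
These are polynomials in $s$. Their values at $u=0$ are
$$\theta_i/h,\qquad-h-4\theta_i/h^2,\qquad\psi_i,\qquad\psi_i' .$$
Let $f^\circ$ be the product of the values corresponding to $f$. The $f^\circ$ form a basis of $\mathbb Z[h^{\pm1}]\otimes\Lambda_g$ over $\mathbb Z[h^{\pm1}]$.

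The coefficient of $t$ in a rational function of $s$ is the sum of its finite residues. So
$$\varphi_m(r_{j,k,f})=0\quad(j>m),\qquad\varphi_m(r_{m,k,f})=(-h)^{2m+k}f^\circ .$$
Given a linear dependence mod $p$, apply $\varphi_m$ with $m$ the least $j$ that occurs. This gives a contradiction. ∎

### 5.2. Proof of Theorem B

In $A_g/2$ we have $a=-2e_2=0$, so $\Pi=1+\alpha t$. Relation (R1) reads $\mathcal G'=\theta t^2\Pi^{-2}\mathcal G$. Since $(t^3/\Pi)'=t^2/\Pi^2$, the series $\mathcal G\prod_i(1+\theta_it^3/\Pi)^{-1}$ has zero derivative. We may therefore write
$$\mathcal G(t)=E(t^2)\prod_i(1+\theta_it^3/\Pi).$$

By (3), $F=t_1+t_2+\alpha t_1t_2$ and $\Pi(F)=\Pi(t_1)\Pi(t_2)$. The mod 2 identity
$$t_1t_2F+F^3+t_1^3\Pi(t_2)+t_2^3\Pi(t_1)=\alpha t_1^2t_2^2\,\Pi(t_1)\Pi(t_2)$$
turns (R2) into (1), with $\tau=t^2$.

The algebra defined by (1) is spanned by the monomials $\alpha^iE_j\psi_L$, and it maps onto $A_g/2$. Comparing Poincaré series shows that it equals $A_g/2$ and that these monomials form a basis.

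Multiplication by $1+\theta_it^3/\Pi$ sends $n_i$ to $\alpha+\theta_i\tau$ and $P+sn_i$ to $s^2$, and it fixes $\psi_i$ and $\psi_i'$. So the $fG$ span the same $\mathbb F_2[s]$-module as the series
$$s^{2(g-|I|-|K|)-1}E(\tau)\prod_{i\in K}\phi_i\prod_{i\in I}(\alpha+\theta_i\tau).\tag{6}$$
The condition that these be polynomials in $s$ is (2). By Theorem 5.1, the relations (2) span $K_g/2$ over $\mathbb F_2[\alpha]\otimes\Lambda_g$. ∎

### 5.3. Mod two pairings

Define a linear functional $\operatorname{tr}_g$ on $A_g/2$ as follows. It takes the value $1$ on $\alpha^iE_j\theta_J$ when $j+|J|=g-1$, and $0$ on all other basis monomials.

**Lemma 5.2.** *In degree $6g-6$, $\operatorname{tr}_g$ is evaluation on $[N_g]$.*

*Proof.* The functional is nonzero in this degree. So it suffices to show that it kills $\alpha^d\psi_L$ times the left side of (2).

Every term is killed unless $\psi_L\prod_{i\in K}\phi_i=\theta_J$ with $r+|J|=g-1$. In that case $K\subset J$, and the degree condition gives $d+|I|=r$. Thus $|I|\le r$, and each subset of $I\setminus J$ contributes $1$. The total is $2^{|I\setminus J|}$. This is even, since $I\subset J$ would give $r+|J|\ge r+|I|+|K|\ge g$. ∎

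A *universal class* is a homogeneous sum of terms $\alpha^iE_j\theta^{[l]}$, regarded in all genera at once. By (1), products of universal classes are universal.

**Lemma 5.3.** *Let $\rho$ be a universal class that is nonzero in some $H^*(N_m;\mathbb F_2)$. Then there is $r\ge1$ such that, for every power of two $u>3r$,*
$$\rho\,\alpha^uE_u\ne0\quad\text{in }H^*(N_{u+r};\mathbb F_2).$$

*Proof.* By Poincaré duality and Lemma 5.2, $\rho$ pairs nontrivially with some $\alpha^{i_0}E_{j_0}\theta_J$. Put $r=m-|J|$. Then $x=\rho\alpha^{i_0}E_{j_0}$ is universal of degree $6r-6$, and $\operatorname{tr}_r(x)=\operatorname{tr}_m(x\theta_J)=1$. It suffices to prove
$$\operatorname{tr}_{u+r}(E_uE_j\theta^{[l]})=\operatorname{tr}_r(E_j\theta^{[l]})\qquad\text{when }2j+3l\le3r-3.\tag{7}$$

Since $\operatorname{tr}$ ignores powers of $\alpha$, we set $\alpha=1$. Let $h_g(X,Z)=(X^g-Z^g)/(X-Z)$. By definition, $\operatorname{tr}_g(E(\tau)e^{\lambda\theta})=h_g(\lambda+\tau,\lambda)$. So (1) gives
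$$\operatorname{tr}_g\big(E(\tau_1)E(\tau_2)e^{\lambda\theta}\big)=h_g(X,Z),\qquad X=\lambda+\tau_1+\tau_2,\quad Z=\lambda+\tau_1\tau_2 .$$
As $u$ is a power of two,
$$h_{u+r}(X,Z)=(\lambda^u+\tau_1^u+\tau_2^u)\,h_r(X,Z)+Z^r(\tau_1+\tau_2+\tau_1\tau_2)^{u-1}.$$

Extract the coefficient of $\tau_1^u\tau_2^j\lambda^l$. The first summand gives the right side of (7). A contribution from the second summand uses $k=r-l$ factors $\tau_1\tau_2$ from $Z^r$. It needs $k\ge1$, and it needs $k-1$ factors $\tau_2$ from the last power. Then $j\ge2k-1$, so $2j+3l\ge3r+k-2>3r-3$. Hence the second summand contributes nothing. ∎

### 5.4. Proof of Theorem C(2)

Modulo $\alpha$, the relations (2) are exactly the monomials $E_j\psi_L$ with $j+|L|\ge g$. So the cokernel of $\alpha$ on $H^*(N_g;\mathbb F_2)$ has Poincaré polynomial $b_g(T)$. By duality, the kernel has Poincaré polynomial $T^{6g-6}b_g(T^{-1})$.

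For $g\ge2$, Proposition 1 of [SS2] says that the mod 2 Poincaré polynomial of $N_g^\#$ is $(1+T^2)(P_{\operatorname{coker}\alpha}+T\,P_{\ker\alpha})$. This gives the formula, which also holds for $N_1^\#=SO(3)$.

The total dimension is $4\sum_{k<g}(g-k)\binom{2g}k=2g\binom{2g}g$. As noted in [SS2, §1], this value forces equality in all the inequalities of their Theorem 1, which is their conjecture. ∎

## 6. Rigidity

Let $\pi$ denote the substitution $\psi_g,\psi_g'\mapsto0$. An *integral form* is a sequence of graded $\mathbb Z[q]$-subalgebras $L_g\subset V_g$, for $g\ge1$, with the following properties.

* **(a)** The map $L_g/qL_g\to V_g/qV_g=H^*(N_g;\mathbb Q)$ is injective, with image $H^*(N_g;\mathbb Z)$.
* **(b)** $L_g$ is invariant under $Sp(2g,\mathbb Z)$.
* **(c)** $\pi$ descends to a map $V_g\to V_{g-1}$ that takes $L_g$ into $L_{g-1}$.

By (a), $L_g$ is free over $\mathbb Z[q]$, and $L_g\cap qV_g=qL_g$.

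**Theorem 6.1.** *For any integral form, the map $\hat A_g\to V_g$ induces an isomorphism $\mathbb L_g\cong L_g$.*

*Proof.* The elements $\alpha,\psi_i,\psi_i'$ lie in $L_g$, by (a) and their degrees. Also $a+\lambda q\in L_g$ for some $\lambda\in\mathbb Q$. Map to $L_1=\mathbb Z[q]$, where $a=-2q$. This shows that $\lambda\in\mathbb Z$. So $S_g$ maps into $L_g$.

We prove by induction on $n$ that
$$e_k\in L_g+q^nV_g\quad\text{for all }k\text{ and }g.\tag{8}$$
For $n=1$ this follows from Fact 1 and (a). For $4n>2k$ it says that $e_k\in L_g$.

**Step 1: the obstruction.** Assume (8). Define
$$D:L_g+q^nV_g\to H^*(N_g;\mathbb Q/\mathbb Z),\qquad D(l+q^nv)=v|_{q=0}.$$
By (a), $D$ is well defined and has kernel $L_g+q^{n+1}V_g$. It is a derivation, where the source acts on the target through reduction mod $q$. It kills $S_g$, and it commutes with $\pi$ and with $Sp(2g,\mathbb Z)$.

Put
$$R(t)=\mathcal G^{-1}D\mathcal G=\sum_kR_kt^k,\qquad\deg R_k=2k-4n .$$
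We must show that $R=0$. Applying $D$ to (R2) and (R3) gives two conditions, in which $q=0$:
$$R(F(t_1,t_2))=R(t_1)+R(t_2),\tag{9}$$
$$R\,fG\ \text{ is a polynomial in }s\text{ for each admissible }f.\tag{10}$$

**Step 2: independence of the genus.** For any abelian group $M$, the $Sp(2g,\mathbb Z)$-invariants of $\Lambda_g\otimes M$ are $\bigoplus_{l\le g}\theta^{[l]}M$. To see this, use the copy of $SL_2(\mathbb Z)$ belonging to each handle, and then permute the handles.

For $g\ge k$, the ideal $K_g$ vanishes in the degree of $R_k$. By Proposition 3.2(3), $R_k$ is then uniquely a combination of the $\epsilon_\nu\theta^{[l]}$ with coefficients in $\mathbb Q/\mathbb Z$. Since $D$ commutes with $\pi$, the same expression gives $R_k$ in every genus.

Fix a prime $p$, and replace $R$ by its $p$-primary part. Suppose $R\neq0$ in some genus. Let $m$ be the least index for which the expression for $R_m$ is nonzero. Then $R_m\ne0$ in genus $m$.

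**Step 3: $p$ odd.** Take $g=m$ and $f=\prod_in_i$, so that $fG=2^ms^{m-1}+\cdots$. The coefficient of $t$ in (10) gives $2^mR_m=0$. This is a contradiction.

**Step 4: $p=2$.** We have $R_1=0$ for degree reasons. Differentiating (9) at $t_2=0$ gives $R'=0$, that is, $kR_k=0$.

If two series $X,X'$ are congruent mod 2, then $X^k\equiv X'^k\pmod{2^{v_2(k)}}$. So $R(X)$ depends only on $X$ mod 2. By (3) and $a=-2e_2$, we have $F(t,t)\equiv\alpha t^2\pmod2$. Hence (9) gives $2R(t)=R(\alpha t^2)$. Iterating,
$$2^wR(t)=\sum_{k\ge m}R_k\,\alpha^{(2^w-1)k}\,t^{2^wk}.\tag{11}$$
In particular,
$$2^wR_k=0\quad\text{whenever }k<2^wm.\tag{12}$$

Thus $R_m=\frac12\rho$, for a universal class $\rho$ that is nonzero in genus $m$. The terms of degree $m$ in (9) show that $\binom mi$ is even for $0<i<m$. So $m$ is a power of two.

Take $r$ as in Lemma 5.3. Choose $w$ so that $2^w>m+r$ and $u=2^wm>3r$. Work in genus $g=u+r$, and note that $(2^w-1)(m+1)\ge g$.

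For $k>m$, put $d=\lfloor k/(m+1)\rfloor\ge1$. By Lemma 4.2, $\alpha^{(2^w-1)k}$ is divisible by $4^d$. On the other hand $k<(d+1)(m+1)\le4^dm$, so $4^dR_k=0$ by (12). Only the first term of (11) survives:
$$2^wR=\tfrac12\,\rho\,\alpha^{u-m}\,t^u .$$

Apply (10), using (6) with $I=K=\emptyset$. We find that $\rho\,\alpha^{u-m}t^{u-2g+1}E(t^2)$ is a polynomial in $s$ over $H^*(N_g;\mathbb F_2)$. The term containing $E_u$ carries the positive power $t^{u-2r+1}$. Hence $\rho\,\alpha^{u-m}E_u=0$, which contradicts Lemma 5.3.

So $R=0$, and the induction is complete.

**Step 5: the presentation.** We now have a map $\hat A_g\to L_g$. It is onto mod $q$, hence onto. Its kernel contains the relations (R3), by Proposition 4.1.

Let $x$ be a homogeneous element of the kernel. By Theorem 5.1 and Proposition 3.2(2), we can subtract a combination of the relations (R3) to obtain $qx'$, with $x'\in\hat A_g$. Since $q$ is not a zero divisor in $L_g$, the element $x'$ also lies in the kernel. Induction on the degree finishes the proof. ∎

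## 7. Proof of Theorem A

By Proposition 3.2 and Theorems 5.1 and 6.1, it remains to show that the Floer rings and the quantum rings each give an integral form.

### 7.1. Instanton Floer homology

We use two standard properties of instanton homology. The first is that cobordisms induce maps over $\mathbb Z$, which satisfy the gluing law and are compatible with $\mu$-classes [BD]. In particular, the pair-of-pants product is integral.

The second is the Morse–Bott description of $\mathbb V_g$ as a deformation of $H^*(N_g;\mathbb Z)$; see [Sc, §6], and compare [Mu1, §3] and [KM2, §3]. We recall it in the form we need.

In the $\mathbb Z/4$-graded theory, the flat connections form one nondegenerate critical manifold $N_g$. Choose a small perturbation that restricts to a Morse function on $N_g$. A trajectory has charge close to $k/2$ for some integer $k\ge0$, and its index is the difference of the Morse indices plus $4k$. Weight such a trajectory by $q^k$. This gives a graded complex
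$$\big(C_{\rm Morse}[q],\ d_0+qd_1+\cdots\big),$$
which at $q=1$ is the Floer complex. It carries rational $\mu$-operators, and a cocycle of degree zero defined by $\Sigma\times D^2$. Modulo $q$, these data compute $H^*(N_g;\mathbb Z)$, cup product with the $\mu$-classes, and the unit.

Let $L_g$ be the cohomology of this complex. There is an exact sequence
$$\cdots\to L_g^{d-4}\xrightarrow{\ q\ }L_g^d\to H^d(N_g;\mathbb Z)\xrightarrow{\ \partial\ }L_g^{d-3}\to\cdots .$$
Monomials in the $\mu$-classes span $H^*(N_g;\mathbb Q)$, and they lift to $L_g\otimes\mathbb Q$. So $\partial$ has torsion image. By induction on $d$, we get $\partial=0$, and $L_g^d$ is torsion-free.

For large $k$, the group $L_g^{d+4k}$ is the part of $\mathbb V_g$ of degree $d$ mod 4. It contains $L_g^d$ with torsion-free quotient. Thus $L_g^d$ consists exactly of those elements of $\mathbb V_g$ that are rational combinations of monomials of degrees $d,d-4,\dots$.

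By Fact 2, the span of these monomials is identified with $V_g^d$. Hence $L_g$ is a graded subring of $V_g$. It satisfies (a), and $L_g/(q-1)=\mathbb V_g$. Diffeomorphisms of $\Sigma$ give (b).

For (c) we follow [Mu1, §4]. Embed $\Sigma_g$ in $\Sigma_{g-1}\times D^2$ by adding a trivial handle. The complement of a tubular neighbourhood induces an integral map $\mathbb V_g\to\mathbb V_{g-1}$. The loops on the new handle are null-homologous. By the gluing law, the map sends each monomial $x$ to $\pi(x)$, up to one overall sign. This proves (c).

### 7.2. Quantum cohomology

The manifold $N_g$ is monotone, with minimal Chern number 2 when $g\ge2$. So the quantum product is defined on $L_g=H^*(N_g;\mathbb Z)[Q]$, where $\deg Q=4$. Fact 2 identifies $L_g\otimes\mathbb Q$ with $V_g$, with $q=(-1)^gQ$. Properties (a) and (b) are immediate.

For $g=2$, property (c) holds because $\pi(L_2)\subset\mathbb Q[q]$ is integral over $\mathbb Z[q]$. So let $g\ge3$.

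The locus $\Gamma=\{A_g=1\}\subset N_g$, where $A_g$ here denotes a holonomy, is an $S^3$-bundle over $N_{g-1}$. It has the section $\{A_g=B_g=1\}$. The classes $\psi_g,\psi_g'$ are dual to $\{A_g=1\}$ and $\{B_g=1\}$, up to order and sign [Th]. Hence
$$H^*(\Gamma;\mathbb Z)=H^*(N_{g-1};\mathbb Z)\oplus\psi\,H^*(N_{g-1};\mathbb Z),$$
where $\psi$ is one of these two classes. In particular, $H^*(N_g;\mathbb Z)\to H^*(\Gamma;\mathbb Z)$ is onto.

The manifold $\Gamma$ is a Lagrangian submanifold of $N_g^-\times N_{g-1}$ [WW]. It is simply connected, hence monotone with minimal Maslov number 4. It is relatively spin, by the surjectivity just noted.

For such a Lagrangian, the pearl complex is a graded deformation over $\mathbb Z[Q]$ of the Morse complex. Its cohomology $QH(\Gamma)$ receives a unital ring homomorphism from the ambient quantum cohomology, which reduces to restriction mod $Q$ [BC, Zp]. The relative spin structure twists sphere counts by a sign character. We therefore get graded ring homomorphisms
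$$L_g\to QH(\Gamma)\leftarrow L_{g-1},$$
each sending $Q$ to $\pm Q$.

Every class in $H^*(\Gamma;\mathbb Z)$ lifts through $L_g$. So $QH(\Gamma)$ is a quotient of $L_g$, is free over $\mathbb Z[Q]$, and equals $L_{g-1}\oplus\psi L_{g-1}$. Dividing by $\psi$ gives a graded ring homomorphism $\pi':L_g\to L_{g-1}$ that agrees with $\pi$ mod $q$. It agrees with $\pi$ on $\alpha,\psi_i,\psi_i'$, and
$$\pi'(q)=\varepsilon q,\qquad\pi'(\beta)=\beta+\lambda q,\qquad\varepsilon=\pm1,\ \lambda\in\mathbb Q .$$

By the recursion for the $\zeta_k$, every complex point of $V_g$ has $\beta=\pm8q$, and has $\beta=8q$ if $\alpha=0$. The ring $V_{g-1}$ has the points $(q,\alpha,\beta)=(1,0,8)$ and $(1,4,-8)$. Pulling these back by $\pi'$ gives $8+\lambda=8\varepsilon$ and $\lambda-8=\pm8$. So $\varepsilon=1$ and $\lambda=0$. Thus $\pi'=\pi$, which proves (c) and completes the proof of Theorem A. ∎

For example, when $g=2$, relation (R3) with $f=n_1n_2$ gives $\alpha^2=4(q-e_2)$. This is the familiar quantum relation on the intersection of two quadrics in $\mathbb P^5$, with $-e_2$ the class of a line.

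## 8. The remaining applications

### Proof of Theorem C(1)

Divisibility follows from Lemma 4.2 and the identity $\beta=\alpha^2+8e_2$. By the same identity, sharpness need only be proved for $\alpha$.

Let $B=(\mathbb L_g/(\psi_i,\psi_i'))\otimes\mathbb Z_{(2)}$. By (2), the ring $B/(2,q)$ is spanned by the $\alpha^iE_j$ with $i+j<g$. So $B$ is generated over $\mathbb Z_{(2)}[q]$ by $g(g+1)/2$ homogeneous elements, one of which is $\alpha^{g-1}$.

On the other hand, $B\otimes\mathbb Q=\mathbb Q[q,\alpha,\beta]/(\zeta_g,\zeta_{g+1})$ is a graded complete intersection, of rank $g(g+1)/2$ over $\mathbb Q[q]$. So these generators form a basis of $B$. Hence $\alpha^{g-1}\neq0$ in $B/(2,q-1)$. ∎

### Proof of Theorem C(3)

Choose $h\in H_2(X;\mathbb Z)$ with $n=h^2>0$ on which the basic classes take distinct values. Blow up $X$ at $n$ points, with exceptional classes $\mathsf E_i$. Let $\Sigma$ be a connected surface of positive genus in the class $h-\sum_i\mathsf E_i$, and let $w=\mathsf E_1$. Then $\Sigma^2=0$ and $w\cdot\Sigma$ is odd.

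By the gluing formula [Mu1, §3], $D^w+D^{w+\Sigma}$ is an integral functional on $\mathbb V_g$, up to a normalizing power of two. Here $\alpha=2\Sigma$ and $\beta=-4x$, where $x$ is the point class, and the $\psi$-classes act as zero. The two summands are supported in different degrees mod 8.

Expand $e^U=Y^{1/2}G$ in powers of $1/z$. Its coefficients lie in $\hat A_g[\frac12]$ and involve only even powers of $q$. So Theorem A gives
$$D^w\big((1+\tfrac x2)\,e^{U}\big)\big|_{q=1}\in\mathbb Z[\tfrac12][[1/z]].$$

The simple type condition lets us put $x=2$ in $U$. Then $y=z\sqrt{z^2+4}$ and $U=\lambda\Sigma$, where $\lambda=-\frac12\operatorname{arcsinh}(2/z)$. By the blow-up formula [FS], the series above equals
$$\pm\sinh\lambda\,\cosh^{n-1}\!\lambda\,\sum_Ka_Ke^{\lambda K\cdot h}.$$

Put $T=e^\lambda$. In the ring $\mathbb Z[\frac12][[T-1]]$, both $1/z=-\frac12\sinh2\lambda$ and $\sinh\lambda\cosh^{n-1}\lambda$ are unit multiples of $T-1$. Hence the Laurent polynomial $\sum_Ka_KT^{K\cdot h}$ lies in this ring. After multiplication by a power of $T$ it becomes a polynomial in $T-1$ over $\mathbb Z[\frac12]$. So every $a_K$ lies in $\mathbb Z[\frac12]$. ∎
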